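\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\cost}{cost}
\newcommand{\ta}{\operatorname{tree-}\!\alpha}
\newcommand{\sm}{\setminus}
\newcounter{tbox}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{tbox}\noindent(\thetbox)\ \emph{#1}\par\medskip}

\title{Thetas and logarithmic tree-independence number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{theta} is the union of three internally disjoint paths of length at least two with the same ends. We prove that every $n$-vertex graph with no induced theta has tree-independence number $O(\lambda+\log n)$, where $\lambda$ is the largest treewidth of a graph whose line graph is an induced subgraph. Neither term can be improved. In particular, the theorem of Abrishami, Chudnovsky, Hajebi and Spirkl on logarithmic treewidth needs neither pyramids nor prisms to be excluded, only line graphs of subdivided walls. It also follows that even-hole-free graphs have logarithmic tree-independence number.

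Chudnovsky, Codsi, Lokshtanov, Milani\v{c} and Sivashankar conjectured that a polylogarithmic bound holds whenever a complete bipartite graph and a wall are excluded as induced minors. We disprove this, with triangle-free graphs whose treewidth and tree-independence number are $\Omega(2^{\sqrt{2\log n}})$.
\end{abstract}

\section{Introduction}

Graphs are finite, without loops or parallel edges, and logarithms have base two. We identify a set of vertices with the subgraph it induces. For $X\subseteq V(G)$, we write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, $N[X]$ for $X\cup N(X)$, and $\alpha(X)$ for the size of a largest stable set in $X$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. A \emph{path in $G$} is always induced, and $P^*$ is the interior of the path $P$. A set $S\subseteq V(G)\sm\{a,b\}$ \emph{separates} $a$ from $b$ if it meets every path from $a$ to $b$. A graph is \emph{$\mathcal H$-free} if it has no induced subgraph isomorphic to a member of $\mathcal H$. An \emph{induced minor} is obtained by deleting vertices and contracting edges.

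A \emph{tree decomposition} of $G$ assigns a \emph{bag} $\chi(t)\subseteq V(G)$ to each node $t$ of a tree, so that every edge lies in a bag and the nodes whose bags contain any given vertex form a non-empty subtree. The \emph{treewidth} $\tw(G)$ is the minimum, over all tree decompositions, of $\max_t|\chi(t)|-1$. The \emph{tree-independence number} $\ta(G)$ is the minimum of $\max_t\alpha(\chi(t))$ \cite{DMS,Yolov}. Let $W_{t\times t}$ be the $t\times t$ wall, and let $\mathcal L_t$ be the family of line graphs of its subdivisions.

A \emph{theta} consists of two non-adjacent vertices and three paths between them with pairwise anticomplete interiors. Sintiari and Trotignon \cite{ST} constructed (theta, triangle)-free graphs with $n$ vertices and treewidth $\Omega(\log n)$. Abrishami, Chudnovsky, Hajebi and Spirkl proved a matching upper bound for a larger class. (Pyramids and generalized prisms are defined in \cite{III}; our proofs do not use them.)

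\begin{theorem}[\cite{III}]\label{old}
For every $t$, every $n$-vertex (theta, pyramid, generalized prism, $K_t$)-free graph has treewidth $O_t(\log n)$.
\end{theorem}

This has since been extended in three directions.
\begin{itemize}
\item (Theta, pyramid, generalized prism)-free graphs have tree-independence number $O(\log^2n)$ \cite{TII}, and in fact $O(\log n)$ \cite{TVIII}.
\item (Even hole, $K_t$)-free graphs have treewidth $O_t(\log n)$ \cite{XV}, and even-hole-free graphs have tree-independence number $O(\log^{10}n)$ \cite{TIV}.
\item (Theta, pyramid, $\mathcal L_t$)-free graphs have tree-independence number at most $\log^{c(t)}n$, and logarithmic treewidth if their clique number is bounded \cite{TVI}.
\end{itemize}
Each of these classes excludes something besides thetas and line graphs of subdivided walls. We show that nothing else is needed. Let $\lambda(G)$ be the largest treewidth of a graph whose line graph is an induced subgraph of $G$. Our main result is the following.

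\begin{theorem}\label{main}
There is a constant $c$ such that every theta-free graph $G$ with $n\geq2$ vertices satisfies $\ta(G)\leq c\,(\lambda(G)+\log n)$.
\end{theorem}

Line graphs of walls show that the first term is needed, and the graphs of \cite{ST} show that the second is. Theorem~\ref{main} has the following consequence, which contains Theorem~\ref{old} and all the bounds listed above.

\begin{corollary}\label{cor}
For every $t$, every $n$-vertex (theta, $\mathcal L_t$)-free graph has tree-independence number $O_t(\log n)$, and has treewidth $O_t(\log n)$ if it is also $K_t$-free. Every $n$-vertex even-hole-free graph has tree-independence number $O(\log n)$.
\end{corollary}

The last bound is also best possible \cite{ST}. Most of the work goes into the next result. It was known for (theta, pyramid, generalized prism)-free graphs \cite{TII}, and with a polylogarithmic bound for (theta, pyramid)-free graphs \cite{TVI}.

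\begin{theorem}\label{pair}
There is a constant $c$ such that in every $n$-vertex theta-free graph, every two non-adjacent vertices are separated by a set $S$ with $\alpha(S)\leq c\log(n-1)$.
\end{theorem}

One would like to weaken the hypothesis on thetas as well. Excluding $K_t$, $K_{t,t}$, subdivided walls and their line graphs as induced subgraphs is not enough, as Pohoata \cite{Pohoata} and Davies \cite{Davies} showed. Their examples have large complete bipartite induced minors, and this leaves the following.

\begin{conjecture}[\cite{TV}]\label{conj}
For every $t$ there exists $d$ such that every $n$-vertex graph with neither $K_{t,t}$ nor $W_{t\times t}$ as an induced minor has tree-independence number $O(\log^dn)$.
\end{conjecture}

Subpolynomial upper bounds are known in this setting \cite{CCFL,TIX}. We show that the conjecture is false. Since thetas are the subdivisions of $K_{2,3}$, our examples also show that Theorem~\ref{main} fails with $K_{2,7}$ in place of $K_{2,3}$.

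\begin{theorem}\label{counter}
There exists $t$ such that for infinitely many $n$ there is an $n$-vertex triangle-free graph $G$ with the following properties.
\begin{enumerate}[(i)]
\item No induced subgraph of $G$ is a subdivision of $K_{2,7}$.
\item Neither $K_{t,t}$ nor $W_{t\times t}$ is an induced minor of $G$.
\item Both $\tw(G)$ and $\ta(G)$ are at least $2^{\sqrt{2\log n}}/24$.
\end{enumerate}
\end{theorem}

We do not know what happens for $K_{2,4}$, $K_{2,5}$ and $K_{2,6}$.

\subsection{Proof outline and organization}

In \cite{III} and \cite{TVI}, the logarithm comes from a partition of the vertices based on degeneracy. Here it comes from halving the graph. Given non-adjacent $a$ and $b$, we delete a set of bounded stability number so that $a$ and $b$ become separated by the neighborhoods of two non-adjacent vertices. These two vertices are joined through each side of the separation. We may therefore keep the smaller side, replace the rest by one new vertex, and obtain a theta-free graph of half the size. The essential point is that two vertices suffice. With three, the replacement could create a theta.

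Several ideas are borrowed. The main tool is the three-in-a-tree theorem of Chudnovsky and Seymour \cite{CS}, which was applied to separating two vertices in \cite{TVI}. Applying it to three long pieces of a Gy\'arf\'as path, as we do in Section~\ref{sec:dom}, comes from \cite{CPPT,TV}. Lemma~\ref{hit} is due to Hajebi and Spirkl \cite{HS}. Combining dominated separators with the separation of pairs follows \cite{XV,HS,TVIII}. Our counterexample builds on the rows and stars of \cite{Pohoata,Davies}, and its recursive bottlenecks are in the spirit of \cite{ST,NSS}.

Section~\ref{sec:basic} collects basic facts, and Section~\ref{sec:esd} derives what we need from the three-in-a-tree theorem. In Section~\ref{sec:shield} we find the two vertices, and in Section~\ref{sec:pair} we prove Theorem~\ref{pair}. Section~\ref{sec:dom} deals with balanced separators, and Section~\ref{sec:proof} completes the proof of Theorem~\ref{main}. Section~\ref{sec:counter} proves Theorem~\ref{counter}, and Section~\ref{sec:alg} records algorithmic consequences.

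\section{Stable sets in theta-free graphs}\label{sec:basic}

A \emph{tripod on} a stable set $Z$ of size three is an induced subdivision of $K_{1,3}$ whose leaves are the vertices of $Z$. For $Z\subseteq N(a)$, let $G(a,Z)=(G\sm N[a])\cup Z$. The following is immediate from the definition of a theta.

\begin{lemma}\label{basic}
Let $G$ be theta-free.
\begin{enumerate}[(a)]
\item If $u,v$ are distinct and non-adjacent, then $\alpha(N(u)\cap N(v))\leq2$.
\item If $A,B,C$ are connected and pairwise anticomplete, then $N(A)\cap N(B)\cap N(C)$ is a clique.
\item If $Z\subseteq N(a)$ is a stable set of size three, then $G(a,Z)$ has no tripod on $Z$.
\end{enumerate}
\end{lemma}

The next lemma is a special case of \cite[Lemma 6.2]{HS}. We include a short proof.

\begin{lemma}\label{hit}
Let $G$ be theta-free, and let $\mathcal B$ be a family of non-empty vertex sets of size at most $s$. Then either four members of $\mathcal B$ are pairwise anticomplete, or some set $T$ with $\alpha(T)<400s^4$ meets every member of $\mathcal B$.
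\end{lemma}

\begin{proof}
Let $m=400s^4$, and let $\mathcal I$ be the family of stable sets of size $m$. We may assume that $\mathcal B$ and $\mathcal I$ are non-empty. Suppose that some $y\colon V(G)\to\mathbb R_{\geq0}$ satisfies $y(B)/s>y(I)/m$ for all $B\in\mathcal B$ and $I\in\mathcal I$. Then the set of vertices $v$ with $y(v)>\max_Iy(I)/m$ meets every $B$ and contains no $I$, as required.

Otherwise, the minimax theorem gives a random $B\in\mathcal B$ and a random $I\in\mathcal I$ such that $\Pr[v\in B]\leq\frac sm\Pr[v\in I]$ for every vertex $v$. Let $I_1,I_2\in\mathcal I$, and put $d(u)=|N[u]\cap I_2|$. By Lemma~\ref{basic}(a), $\sum_{u\in I_1}d(u)(d(u)-1)\leq2m^2$, so $\sum_{u\in I_1}d(u)\leq3m^{3/2}$ by convexity. Hence two independent copies of $B$ fail to be anticomplete with probability at most $(s/m)^2\cdot3m^{3/2}=3/20$. Since $6\cdot3/20<1$, four independent copies are pairwise anticomplete with positive probability.
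\end{proof}

\section{Extended strip decompositions}\label{sec:esd}

A set $Z\subseteq V(G)$ is \emph{constricted} if no induced tree contains three of its vertices. An \emph{extended strip decomposition} of $(G,Z)$ consists of a graph $H$, a \emph{piece} $\eta(x)\subseteq V(G)$ for every vertex, edge and triangle $x$ of $H$, and a set $\eta(e,u)\subseteq\eta(e)$ for every edge $e$ of $H$ and end $u$ of $e$. Writing $\Omega_u=\bigcup_{e\ni u}\eta(e,u)$, we require the following.
\begin{itemize}
\item The pieces are pairwise disjoint, possibly empty, and have union $V(G)$.
\item For distinct edges $e,f$, vertices $x\in\eta(e)$ and $y\in\eta(f)$ are adjacent if and only if $e$ and $f$ have a common end $u$ with $x\in\eta(e,u)$ and $y\in\eta(f,u)$.
\item $N(\eta(u))\subseteq\Omega_u$ for every vertex $u$.
\item For every triangle $\Delta$, each vertex of $N(\eta(\Delta))$ lies in $\eta(uv,u)\cap\eta(uv,v)$ for some edge $uv$ of $\Delta$.
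\item For every $z\in Z$, some vertex $u$ of degree one in $H$ has $\Omega_u=\{z\}$.
\end{itemize}

\begin{theorem}[\cite{CS}]\label{tree}
If $G$ is connected and $Z$ is a constricted set with $|Z|\geq2$, then $(G,Z)$ has an extended strip decomposition.
\end{theorem}

\subsection{The structure of a decomposition}

In this subsection $G$ is connected and $Z=\{z_1,z_2,z_3\}$ is constricted. We fix a decomposition with $|V(H)|+|E(H)|$ minimum. A \emph{rung} of $e=uv$ is a shortest path in $\eta(e)$ from $\eta(e,u)$ to $\eta(e,v)$.

\begin{lemma}\label{rungs}
The graph $H$ has no isolated vertex, every edge has a rung, and $\tw(H)\leq\lambda(G)$.
\end{lemma}

\begin{proof}
The piece of an isolated vertex is empty, so such a vertex could be deleted. Suppose that $e=uv$ has no rung. Then $\eta(e)$ is the union of anticomplete sets $A\supseteq\eta(e,u)$ and $B\supseteq\eta(e,v)$. If $u$ has degree one and $\Omega_u=\{z_i\}$, then $A\cup\eta(u)$ has no neighbors and contains exactly one vertex of $Z$, contrary to connectivity. The same holds for $v$, so $Z\cap\eta(e)=\emptyset$. Move $A$ into $\eta(u)$, move $B$ into $\eta(v)$, move $\eta(uvx)$ into $\eta(x)$ for every triangle $uvx$, and delete $e$. This gives a smaller decomposition, a contradiction. Finally, one rung for each edge together induce the line graph of a subdivision of $H$.
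\end{proof}

For $e=uv$, let $\Pi_e$ be the union of $\eta(e)$, $\eta(u)$, $\eta(v)$ and the pieces of all triangles containing $e$. Every piece lies in some $\Pi_e$, and by definition
\[
N(\Pi_e)\subseteq(\Omega_u\cup\Omega_v)\sm\eta(e).\tag{$*$}
\]
The following is close to \cite[Lemma 6.8]{CPPT}.

\begin{lemma}\label{three}
Let $Q_1,Q_2,Q_3$ be pairwise anticomplete connected sets with $z_i\in Q_i$. Then each $\Omega_u$ meets at most one of them. If $Q_i$ is disjoint from $\Omega_u\cup\Omega_v$ for an edge $e=uv$, then $Q_i$ is anticomplete to $\Pi_e$.
\end{lemma}

\begin{proof}
If $z_i\in\Pi_e$, then $\Omega_u$ or $\Omega_v$ equals $\{z_i\}$. So the second assertion follows from $(*)$.

Suppose that $Q_1$ and $Q_2$ both meet $\Omega_u$. As they are anticomplete, there is an edge $e=uv$ with $(Q_1\cup Q_2)\cap\Omega_u\subseteq\eta(e,u)$. Let $i\in\{1,2\}$. We claim that either $\Omega_v=\{z_i\}$, or $Q_i$ meets both $\Omega_v\sm\eta(e)$ and $\eta(e,v)$.

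Since $|\Omega_u|\geq2$, we may assume that $z_i\notin\Pi_e$. Then $Q_i$ meets $N(\Pi_e)$, and so it meets $\Omega_v\sm\eta(e)$. Let $C=(\eta(e)\sm\eta(e,v))\cup\eta(u)$. Then $N(C)\subseteq\eta(e,v)\cup(\Omega_u\sm\eta(e))$, while $Q_i$ meets $C\cup\eta(e,v)$ and is not contained in $C$. Hence $Q_i$ meets $\eta(e,v)$, as claimed.

In particular $Q_1$ and $Q_2$ both meet $\Omega_v$, so the second outcome holds for both. But then an edge joins $Q_1$ to $Q_2$, a contradiction.
\end{proof}

Now let $G_0$ be a theta-free induced subgraph of $G$. For each $u$, the sets $\eta(e,u)\cap G_0$ are pairwise complete, so at most one of them has stability number greater than two. Hence we can choose an edge $f_u=uu^+$ such that
\[
K_u=(\Omega_u\sm\eta(f_u))\cap G_0\quad\text{satisfies}\quad\alpha(K_u)\leq2.
\]
Fix any such choice, and let $K=\bigcup_uK_u$.

\begin{lemma}\label{trim}
Let $e=uv$ be an edge of $H$.
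\begin{enumerate}[(a)]
\item $\alpha(K\cap N[\Pi_e])\leq8$.
\item If $C\subseteq G_0\sm(K_u\cup K_v)$ is connected and meets $\eta(e)$, then $C\subseteq\Pi_e$, and every neighbor of $C$ in $G_0\sm\Pi_e$ lies in $K_x$ for an end $x$ of $e$ with $f_x=e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By $(*)$, a vertex of $K\cap N[\Pi_e]$ lies in $K_u\cup K_v$, in $\eta(f_u)$ or in $\eta(f_v)$. So it lies in $K_u\cup K_v\cup K_{u^+}\cup K_{v^+}$, which proves (a).

For (b), take the union of $\eta(e)$, of $\eta(x)$ for each end $x$ of $e$ with $f_x=e$, and, if $f_u=f_v=e$, of the pieces of the triangles containing $e$. Let $D$ be its intersection with $G_0\sm(K_u\cup K_v)$. A vertex of $D\cap\eta(e)$ can lie in $\Omega_x$ only if $f_x=e$. It follows that every neighbor of $D$ in $G_0$ lies in $\eta(e)\cap(K_u\cup K_v)$, or in $K_x$ for an end $x$ with $f_x=e$. Thus $C\subseteq D\subseteq\Pi_e$, and (b) follows.
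\end{proof}

\subsection{Cutting off one of three sets}

\begin{theorem}\label{cutvertex}
Let $G$ be theta-free, and let $Q_1,Q_2,Q_3$ be pairwise anticomplete connected sets with $z_i\in Q_i$. Suppose there is no tripod on $Z=\{z_1,z_2,z_3\}$, and let $b$ be anticomplete to $Q_1\cup Q_2\cup Q_3$. Then for some $\{i,j,l\}=\{1,2,3\}$ there is a connected set $D\subseteq G\sm N[Z]$, containing $b$ and anticomplete to $Q_i$, such that
\[
\alpha\bigl(N(D)\sm(N(z_j)\cup N(z_l))\bigr)\leq36.
\]
\end{theorem}

\begin{proof}
Let $G_0=G\sm N[Z]$. If some $z_i$ is not in the component of $G$ containing $b$, take $D$ to be the component of $G_0$ containing $b$. So we may assume that $G$ is connected.

Obtain $G^*$ from $G$ by making each $N(z_i)$ a clique. No new edge has an end in $G_0$, and $Q_1,Q_2,Q_3$ remain pairwise anticomplete. An induced tree of $G^*$ containing $Z$ has exactly one vertex in each $N(z_i)$. It therefore uses no new edge, and contains a tripod of $G$ on $Z$. Hence $Z$ is constricted in $G^*$. Apply the previous subsection to $G^*$ and $G_0$, choosing $f_u$ with $b\in\eta(f_u)$ whenever this is allowed.

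\sta{\label{bK}If $b\in K_u$, then $\Omega_u$ is disjoint from $Q_1\cup Q_2\cup Q_3$.}

Let $b\in\eta(e,u)$. Since $e$ was not allowed as $f_u$, there is a stable set of size three in $(\Omega_u\sm\eta(e))\cap G_0$. Let $y\in\Omega_u\cap(Q_1\cup Q_2\cup Q_3)$. As $y$ is not adjacent to $b$, we have $y\in\eta(e,u)$. Then both $y$ and $b$ are complete in $G$ to this stable set, contrary to Lemma~\ref{basic}(a). This proves (\ref{bK}).\medskip

Let $D$ be the component of $G_0\sm(K\sm\{b\})$ containing $b$.

\sta{\label{F}There is a set $F$ of at most three edges of $H$ such that $D\subseteq\bigcup_{f\in F}\Pi_f$, and some $Q_i$ is disjoint from $\Omega_x$ for all ends $x$ of edges of $F$.}

A component of $G_0\sm K$ either meets $\eta(f)$ for some edge $f$, and then lies in $\Pi_f$ by Lemma~\ref{trim}(b), or lies in the piece of a vertex or triangle. So if $b\notin K$, a single edge will do, by Lemma~\ref{three}.

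Suppose that $b\in K$, say $b\in\eta(e)$, and let $F=\{e\}\cup\{f_u:b\in K_u\}$. Let $C$ be a component of $D\sm\{b\}$. If $C$ lies in the piece of a vertex or triangle, or meets $\eta(e)$, then $C\subseteq\Pi_e$. If $C$ meets $\eta(f)$ with $f\neq e$, then $C\subseteq\Pi_f$ and $f\in F$ by Lemma~\ref{trim}(b). The ends of edges of $F$ are the two ends of $e$, together with $u^+$ for each end $u$ of $e$ with $b\in K_u$. By (\ref{bK}), at most two of the corresponding sets $\Omega_x$ meet $Q_1\cup Q_2\cup Q_3$. With Lemma~\ref{three}, this proves (\ref{F}).\medskip

By Lemma~\ref{three}, $Q_i$ is anticomplete to $\Pi_f$ for every $f\in F$, and hence to $D$. By Lemma~\ref{trim}(a), $\alpha(N(D)\cap G_0)\leq24$. It remains to consider $M=(N(D)\cap N(z_i))\sm(N(z_j)\cup N(z_l))$. By $(*)$, each vertex of $M$ lies in $\Omega_x\sm\eta(f)$ for one of at most six pairs $(f,x)$, where $f\in F$ and $x$ is an end of $f$. For such a pair, choose $r\in\eta(f,x)$ by Lemma~\ref{rungs}. Then $r\notin N[z_i]$, so the edges of $G^*$ from $r$ to $M$ are edges of $G$. Thus $M\cap(\Omega_x\sm\eta(f))\subseteq N_G(r)\cap N_G(z_i)$, and so $\alpha(M)\leq12$. This proves Theorem~\ref{cutvertex}.
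\end{proof}

A \emph{weight function} is a map $w\colon V(G)\to[0,1]$ with $w(V(G))\leq1$. A set is \emph{heavy} if its weight exceeds $1/2$, and $S$ is a \emph{balanced separator} if $G\sm S$ has no heavy component. Note that every two heavy sets meet.

\begin{theorem}\label{cutweight}
Let $G$ be theta-free with a weight function $w$, and let $Q_1,Q_2,Q_3$ be pairwise anticomplete paths, where $z_i$ is an end of $Q_i$. Suppose there is no tripod on $Z=\{z_1,z_2,z_3\}$. Then there are $i$ and a set $S$ with $\alpha(S)\leq8\lambda(G)$ such that every heavy component of $G\sm(N[Z]\cup S)$ is anticomplete to $Q_i$.
\end{theorem}

\begin{proof}
Let $G_0=G\sm N[Z]$. Deleting $N(Z)\sm(Q_1\cup Q_2\cup Q_3)$, we may assume that each $z_i$ has degree at most one, so $Z$ is constricted. We may assume that some component of $G$ is heavy and contains $Z$, as otherwise $S=\emptyset$ will do. So we may assume that $G$ is connected, and use the previous subsection.

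Take a tree decomposition $(T,\chi)$ of $H$ with bags of size at most $\lambda(G)+1\leq2\lambda(G)$. The \emph{support} of a piece $\eta(x)$ is the vertex set of $x$, which is a clique of $H$. Assign each piece, with its weight, to a node whose bag contains its support. Choose $t$ so that every component of $T\sm t$ receives weight at most $1/2$. Let $X=\chi(t)$ and $S=\bigcup_{u\in X}(K_u\cup K_{u^+})$.

Let $C$ be a heavy component of $G_0\sm S$. By Lemma~\ref{three}, it is enough to show that $C\subseteq\Pi_e$ for some $e$. If $C$ meets $\Omega_u$ with $u\in X$, then it meets $\eta(f_u)$, and Lemma~\ref{trim}(b) applies. We are also done if $C$ lies in one piece. Suppose that neither holds. Whenever an edge of $C$ joins two pieces, their supports share a vertex $u$ such that the edge meets $\Omega_u$, and so $u\notin X$. Hence the supports of all pieces met by $C$ meet a single component of $H\sm X$. These pieces are assigned to a single component of $T\sm t$, so $w(C)\leq1/2$, a contradiction.
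\end{proof}

\section{Shielding a vertex with two neighbors}\label{sec:shield}

The goal of this section is the following.

\begin{theorem}\label{shield}
There is a constant $c_1$ with the following property. Let $a,b$ be non-adjacent vertices of a theta-free graph $G$. Then there are a stable set $Y\subseteq N(a)\sm N(b)$ with $|Y|\leq2$, and a set $S\subseteq V(G)\sm\{a,b\}$ with $\alpha(S)\leq c_1$, such that every path from $a$ to $b$ in $G\sm S$ meets $N(Y)\sm N[a]$.
\end{theorem}

By Lemma~\ref{basic}(a) we can afford to put $N(a)\cap N(b)$ in $S$. So throughout this section we assume that $a$ and $b$ have no common neighbor. The \emph{first vertex} of a path from $a$ to $b$ is its unique vertex in $N(a)$.

Let $\mathcal F$ be a family of paths from $a$ to $b$. A \emph{cover} of $\mathcal F$ is a pair $(Y,S)$, with $Y\subseteq N(a)$ and $S\subseteq V(G)\sm\{a,b\}$, such that $P^*$ meets $N[Y]\cup S$ for every $P\in\mathcal F$. Let $\cost(\mathcal F)$ be the minimum of $|Y|+\alpha(S)$ over all covers. This is monotone and subadditive. For $Q\subseteq V(G)\sm\{a,b\}$, let $\nu(Q)$ be the cost of the family of all paths from $a$ to $b$ whose interior meets $N[Q]$.

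\begin{lemma}\label{forty}
Let $Q_1,Q_2,Q_3$ be pairwise anticomplete paths in $G\sm(\{a\}\cup N[b])$, where $Q_i\cap N(a)$ consists of one end $z_i$ of $Q_i$. Then $\nu(Q_i)\leq40$ for some $i$.
\end{lemma}

\begin{proof}
Let $Z=\{z_1,z_2,z_3\}$ and $G'=G(a,Z)$. By Lemma~\ref{basic}(c), Theorem~\ref{cutvertex} applies to $G'$. Let $i,j,l$ and $D$ be as it provides, and let
\[
S=N_{G'}(D)\sm(N(z_j)\cup N(z_l)),\qquad C=N(a)\cap N(D)\cap N(Q_i\sm\{z_i\}).
\]
Then $\alpha(S)\leq36$, and $C$ is a clique by Lemma~\ref{basic}(b).

Let $P$ be a path from $a$ to $b$ whose interior meets $N[Q_i]$, and let $x$ be its first vertex. If $P\sm\{a,x\}\not\subseteq D$, then $P^*$ meets $N_{G'}(D)$. Otherwise $x\in N(D)\cap N[Q_i]$, so $x\in N[z_i]\cup C$. Hence $(Z,S\cup C)$ covers all such paths.
\end{proof}

\begin{lemma}\label{cover}
The family of all paths from $a$ to $b$ has cost less than $2^{15}$.
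\end{lemma}

\begin{proof}
Suppose not. Given a path $P$ from $a$ to $b$, follow $P^*$ from its first vertex, and stop as soon as the subpath $Q(P)$ traversed either contains a neighbor of $b$ or satisfies $\nu(Q(P))>40$. Let $s(P)$ be the last vertex of $Q(P)$, and let $Q'(P)=Q(P)\sm\{s(P)\}$. We do not stop at the first vertex, so $Q'(P)\neq\emptyset$ and $s(P)\notin N[a]$. Also $\nu(Q'(P))\leq40$.

\sta{\label{nine}There are paths $P_1,\dots,P_9$ from $a$ to $b$ such that for $i<j$, $P_j^*$ is anticomplete to $Q'(P_i)$ and $s(P_j)\notin N[s(P_i)]$.}

Let $\mathcal F_0$ be the family of all paths from $a$ to $b$. Suppose that $1\leq i\leq9$, and that $\mathcal F_{i-1}$ is defined and satisfies $\cost(\mathcal F_{i-1})+82\geq2^{16-i}$. Then $\cost(\mathcal F_{i-1})>1$, so the vertices $s(P)$ with $P\in\mathcal F_{i-1}$ do not form a clique. Take two of them that are non-adjacent. By Lemma~\ref{basic}(a) and subadditivity, for one of the two, say $s(P_i)$, the paths $P\in\mathcal F_{i-1}$ with $s(P)\notin N[s(P_i)]$ have cost at least $(\cost(\mathcal F_{i-1})-2)/2$. Let $\mathcal F_i$ consist of those among them whose interior is anticomplete to $Q'(P_i)$. Then $\cost(\mathcal F_i)\geq\cost(\mathcal F_{i-1})/2-41$, so $\cost(\mathcal F_i)+82\geq2^{15-i}$. This proves (\ref{nine}).\medskip

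For $i<j$, the paths $Q(P_i)$ and $Q(P_j)$ are disjoint, and every edge between them joins $s(P_i)$ to $Q'(P_j)$. For each $i$, there is such an edge for at most one $j>i$. Indeed, otherwise $a$ and $s(P_i)$ both have neighbors in three of the pairwise anticomplete sets $Q'(P_1),\dots,Q'(P_9)$, contrary to Lemma~\ref{basic}(b).

So the pairs $ij$ for which such an edge exists form a forest, and therefore five of the paths $Q(P_i)$ are pairwise anticomplete. By Lemma~\ref{basic}(b), at most two of these contain a neighbor of $b$. The other three contradict Lemma~\ref{forty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shield}]
Let $s=2^{15}$. Let $\mathcal B$ be the family of all sets $Y$ with $|Y|\leq s$ such that, for some $S$ with $\alpha(S)\leq s+400s^4$, the pair $(Y,S)$ covers all paths from $a$ to $b$. We may assume that $\emptyset\notin\mathcal B$. If $T\subseteq N(a)$ and $\alpha(T)<400s^4$, then Lemma~\ref{cover} applied to $G\sm T$ gives a member of $\mathcal B$ disjoint from $T$. So by Lemma~\ref{hit} there are pairwise anticomplete $Y_1,\dots,Y_4\in\mathcal B$. Let $S_1,\dots,S_4$ be the corresponding sets, and let $Y^*=Y_1\cup\dots\cup Y_4$.

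Let $S$ be the union of the following sets:
\begin{itemize}
\item $S_1,\dots,S_4$ and $Y^*$;
\item $(N(y)\cap N(y'))\sm\{a\}$, for all distinct non-adjacent $y,y'\in Y^*$;
\item for each stable set $Z=\{z_1,z_2,z_3\}\subseteq Y^*$, the set $N_{G(a,Z)}(D)\sm(N(z_j)\cup N(z_l))$ obtained from Theorem~\ref{cutvertex} applied to $G(a,Z)$ with $Q_k=\{z_k\}$ for $k=1,2,3$.
\end{itemize}
Then $a,b\notin S$, and $\alpha(S)$ is at most an absolute constant. For $y\in Y^*$, let $\mathcal P_y$ be the set of paths from $a$ to $b$ in $G\sm S$ that meet $N(y)\sm N[a]$.

\sta{\label{triple}For every stable set $Z=\{z_1,z_2,z_3\}\subseteq Y^*$, one of $\mathcal P_{z_1},\mathcal P_{z_2},\mathcal P_{z_3}$ is contained in the union of the other two.}

Let $i,j,l$ and $D$ be as in the definition of $S$. A path in $\mathcal P_{z_i}$ has a subpath in $G\sm N[a]$ from $N(z_i)$ to $b$. This subpath starts outside $D$ and ends in $D$. It avoids $S$, so it meets $N(z_j)\cup N(z_l)$. This proves (\ref{triple}).\medskip

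Call $Y\subseteq Y^*$ a \emph{transversal} if it has at most one vertex in each $Y_i$; such a set is stable. Choose a transversal $Y$ with $|Y|\leq2$ and with $\bigcup_{y\in Y}\mathcal P_y$ maximal. Suppose that some path $P$ from $a$ to $b$ in $G\sm S$ is not in this union. The interior of $P$ meets $N(Y_i)$ for all four values of $i$, and its first vertex lies in $N(Y_i)$ for at most one. Hence $P\in\mathcal P_{y'}$ for some $y'\notin Y$ such that $Y\cup\{y'\}$ is a transversal. By (\ref{triple}), a subset of $Y\cup\{y'\}$ of size at most two contradicts the choice of $Y$. This proves Theorem~\ref{shield}.
\end{proof}

\section{Separating two vertices}\label{sec:pair}

We begin with a way of replacing two vertices by one without creating a theta.

\begin{lemma}\label{merge}
Let $G$ be theta-free, let $Y$ be a stable set with $|Y|\leq2$, let $F\subseteq V(G)\sm Y$, and let $X=F\cap N(Y)$. If $Y=\{y,y'\}$ has size two, assume that
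\begin{itemize}
\item no vertex of $X$ is adjacent to both $y$ and $y'$; and
\item for every $U\subseteq X$ with $|U|\leq3$, some path from $y$ to $y'$ has interior anticomplete to $(F\sm X)\cup U$.
\end{itemize}
Then the graph obtained from $F$ by adding a vertex $q$ with neighborhood $X$ is theta-free.
\end{lemma}

\begin{proof}
Suppose it contains a theta $\Theta$. Then $q\in\Theta$. The set $U=\Theta\cap X$ consists of the two or three neighbors of $q$ in $\Theta$. If some vertex of $Y$ is complete to $U$, replacing $q$ by that vertex gives a theta in $G$. Otherwise $|Y|=2$, and we may assume that $y'$ has exactly one neighbor in $U$. Replacing $q$ by the given path from $y$ to $y'$ then subdivides one edge of $\Theta$, and again gives a theta in $G$.
\end{proof}

\begin{lemma}\label{middle}
There is a constant $c_2$ with the following property. Let $a,b$ be non-adjacent vertices of a theta-free graph $G$. Then there are a stable set $Z$ with $|Z|\leq2$, anticomplete to $\{a,b\}$, and a set $S$ with $\alpha(S)\leq c_2$, such that $N[Z]\cup S$ separates $a$ from $b$.
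\end{lemma}

\begin{proof}
Let $Y$ and $S_1$ be given by Theorem~\ref{shield}. If $|Y|=2$, add to $S_1$ all common neighbors of the two vertices of $Y$ other than $a$. Let $F=V(G)\sm(N[a]\cup S_1)$, and obtain $G'$ from $F$ by adding a vertex $q$ with neighborhood $F\cap N(Y)$. By Lemma~\ref{merge}, with $a$ as the interior of the required path, $G'$ is theta-free.

The vertices $q$ and $b$ are non-adjacent. Apply Theorem~\ref{shield} to them in $G'$, obtaining $Z$ and $S_2$. Then $Z\subseteq F\sm N[b]$, so $Z$ is anticomplete to $\{a,b\}$. Every path from $a$ to $b$ in $G\sm S_1$ meets $F\cap N(Y)$. Its subpath from the last such vertex to $b$ forms, together with $q$, a path of $G'$. It therefore meets $N(Z)\cup S_2$, and $S=S_1\cup S_2$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pair}]
Let $c=c_2+28$, and let $a,b$ be non-adjacent. We use induction on $n$; the case $n=2$ is trivial. Let $Z$ and $S$ be as in Lemma~\ref{middle}. We may assume that $Z\neq\emptyset$. If $|Z|=2$, add to $S$ the common neighbors of the two vertices of $Z$.

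Let $A$ and $B$ be the components of $G\sm(N[Z]\cup S)$ containing $a$ and $b$. By Lemma~\ref{basic}(b), the set $C=(N(A)\cap N(B))\sm S$ is a union of at most two cliques. Let
\[
X_A=N(A)\sm(S\cup C),\qquad X_B=N(B)\sm(S\cup C).
\]
These are subsets of $N(Z)$, and the sets $A\cup X_A$, $B\cup X_B$ and $Z$ are pairwise disjoint. By symmetry we may assume that $|A\cup X_A|\leq(n-1)/2$.

If $Z=\{z,z'\}$ and $\alpha(X_B\cap N(z))\leq3$, then $N[z']\cup S\cup C\cup(X_B\cap N(z))$ separates $a$ from $b$. In that case we replace $Z$ by $\{z'\}$ and $S$ by $S\cup C\cup(X_B\cap N(z))$, and repeat the previous paragraph. So we may assume that one of the following holds.
\begin{itemize}
\item $|Z|=1$ and $\alpha(S)\leq c_2+7$. In this case let $T=\emptyset$.
\item $Z=\{z,z'\}$, $\alpha(S)\leq c_2+2$, and there are stable sets $I\subseteq X_B\cap N(z)$ and $I'\subseteq X_B\cap N(z')$ of size four. In this case let $T$ be the set of vertices of $X_A$ with at least two neighbors in $I$ or at least two in $I'$. By Lemma~\ref{basic}(a), $\alpha(T)\leq24$.
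\end{itemize}
In both cases $\alpha(S\cup C\cup T)\leq c$. Let $X=X_A\sm T$, and obtain $G'$ from $A\cup X$ by adding a vertex $q$ with neighborhood $X$.

\sta{\label{tf}$G'$ is theta-free.}

We apply Lemma~\ref{merge} to $Z$ and $F=A\cup X$. Only the case $|Z|=2$ needs checking. Let $U\subseteq X$ with $|U|\leq3$. There are $x\in I$ and $x'\in I'$ with no neighbor in $U$. The set $B\cup\{x,x'\}$ is anticomplete to $A\cup U$, and it contains the interior of a path from $z$ to $z'$. This proves (\ref{tf}).\medskip

Now $a$ and $q$ are non-adjacent, and $|V(G')|-1\leq(n-1)/2$. Inductively, some set $S'$ with $\alpha(S')\leq c\log(n-1)-c$ separates $a$ from $q$ in $G'$. Every path from $a$ to $b$ first leaves $A$ at a vertex of $S\cup C\cup T\cup X$. Hence $S\cup C\cup T\cup S'$ separates $a$ from $b$. This proves Theorem~\ref{pair}.
\end{proof}

\section{Dominated balanced separators}\label{sec:dom}

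A version of the next theorem for (theta, pyramid)-free graphs appears in \cite{TVI}.

\begin{theorem}\label{dom}
Let $G$ be theta-free with a weight function $w$. Then there are sets $Y$ and $S$ with $|Y|\leq73$ and $\alpha(S)\leq584\lambda(G)$ such that $N[Y]\cup S$ is a balanced separator.
\end{theorem}

\begin{proof}
For $X\subseteq V(G)$, let $\rho(X)$ be the least integer $k\geq0$ for which there are $Y,S$ with $|Y|\leq k$ and $\alpha(S)\leq8k\lambda(G)$ such that every heavy component of $G\sm(N[Y]\cup S)$ is anticomplete to $X$. Then $\rho$ is monotone and subadditive, and $\rho(\{v\})\leq1$ for every vertex $v$.

\sta{\label{rho}Let $U\subseteq V(G)$, and let $G'$ be an induced subgraph containing $G\sm N[U]$. Let $Q_1,Q_2,Q_3$ be pairwise anticomplete paths in $G'$, where $z_i$ is an end of $Q_i$. If $G'$ has no tripod on $Z=\{z_1,z_2,z_3\}$, then $\rho(Q_i)\leq\rho(U)+3$ for some $i$.}

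Let $Y,S$ attain $\rho(U)$, and let $i$ and $S'$ be given by Theorem~\ref{cutweight} applied to $G'$. A heavy component of $G\sm(N[Y\cup Z]\cup S\cup S')$ is anticomplete to $U$. So it lies in a heavy component of $G'\sm(N[Z]\cup S')$, and is anticomplete to $Q_i$. This proves (\ref{rho}).\medskip

By the Gy\'arf\'as path argument (see \cite[Lemma 5.3]{CPPT}), there is a path $P$ such that $N[P]$ is a balanced separator. No heavy connected set is anticomplete to $P$, so it suffices to show that $\rho(P)\leq73$. Suppose not. Adding a vertex raises $\rho$ by at most one, so $P$ has three pairwise anticomplete subpaths $Q_1,Q_2,Q_3$ with $\rho(Q_i)\geq24$.

Let $A_i$ be an initial segment of $Q_i$ with $\rho(A_i)=5$, and let $z_i$ be the next vertex of $Q_i$. Let $U=A_1\cup A_2\cup A_3$ and $Z=\{z_1,z_2,z_3\}$. Then $\rho(U)\leq15$ and $\rho(Q_i\sm A_i)\geq19$. By (\ref{rho}), the graph $(G\sm N[U])\cup Z$ has a tripod $T$ on $Z$.

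Now $T\cup U$ is an induced subdivision of $K_{1,3}$. Let $v$ be its center, and let $L_1,L_2,L_3$ be the components of $(T\cup U)\sm\{v\}$, where $A_i\subseteq L_i$. Let $Z'$ be the set of neighbors of $v$ in $T$. By Lemma~\ref{basic}(c), we may apply (\ref{rho}) to $\{v\}$, $G(v,Z')$ and $L_1,L_2,L_3$. This gives $\rho(L_i)\leq4$ for some $i$, contrary to $\rho(A_i)=5$.
\end{proof}

\section{Putting everything together}\label{sec:proof}

We need one more known result.

\begin{lemma}[{\cite[Lemma 7.1]{TII}}]\label{septa}
Let $d$ be a positive integer. If for every weight function on $G$ there is a balanced separator $S$ with $\alpha(S)\leq d$, then $\ta(G)\leq5d$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $c$ be as in Theorem~\ref{pair}, and fix a weight function. Say that $v$ is \emph{central} if it lies in a heavy component of $G\sm S$ for every $S\subseteq V(G)\sm\{v\}$ with $\alpha(S)\leq c\log n$. By Theorem~\ref{pair}, the central vertices form a clique $K$.

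Apply Theorem~\ref{dom} to $G\sm K$, obtaining $Y$ and $S$. For each $y\in Y$, choose a set $S_y$ showing that $y$ is not central. Let $S^*=K\cup S\cup\bigcup_{y\in Y}S_y$. Suppose that $G\sm S^*$ has a heavy component $C$. Then $C$ meets $N[y]$ for some $y\in Y$. So $C\cup\{y\}$ is a heavy connected subset of $G\sm S_y$, contrary to the choice of $S_y$. Hence $S^*$ is a balanced separator, and
\[
\alpha(S^*)\leq1+584\lambda(G)+73c\log n.
\]
The result follows from Lemma~\ref{septa}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Every graph of sufficiently large treewidth has a subdivision of $W_{t\times t}$ as a subgraph \cite{RS}. So $\lambda$ is bounded on $\mathcal L_t$-free graphs, which gives the first assertion. By \cite{KO} (see \cite[Theorem 3.3]{III}), (theta, $K_t$)-free graphs have degeneracy, and hence chromatic number, bounded in terms of $t$. So every bag $X$ satisfies $|X|=O_t(\alpha(X))$, which gives the second. Finally, every theta and every prism contains an even hole, and for large $t$ every member of $\mathcal L_t$ contains a prism.
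\end{proof}

\section{Graphs of larger treewidth}\label{sec:counter}

In this section we prove Theorem~\ref{counter}.

\subsection{The construction}

The vertices of the graph $G_h$ form an array with $2^h$ rows and $N_h$ columns. Consecutive vertices in a row are adjacent. All other edges are \emph{vertical}, that is, they have both ends in one column. The graph $G_0$ has one row and two columns.

For $h\geq1$, let $m=2^{h-1}$, let $U$ be the set of the first $m$ rows, and let $L$ be the set of the last $m$. The columns of $G_h$ form five consecutive \emph{phases}.
\begin{itemize}
\item Each of phases 1, 3 and 5 consists of a copy of $G_{h-1}$ on the rows $U$ and a copy on the rows $L$, in the same columns.
\item Phase 2 consists of $m$ \emph{star columns}, with a copy of $G_{h-1}$ on the rows $L$ between each two consecutive ones. In the $i$th star column, the vertex $u_i$ in the $i$th row of $U$ is complete to the set $S_i$ of vertices of that column in the rows $L$. We call $u_i$ a \emph{hub of level $h$}.
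\item Phase 4 is like phase 2, with $U$ and $L$ exchanged.
\end{itemize}
There are no other vertical edges.

A \emph{block of level $j$} is any copy of $G_j$ arising in the recursion, including $G_h$ itself. The two end columns of a block contain no vertical edge of the block, and a block is joined to the rest of the graph only by horizontal edges at these columns. When discussing phase 2 of a block, we write $A,A'$ for its blocks on the rows $U$ in phases 1 and 3. We write $B_0,\dots,B_m$ for its blocks on the rows $L$ in phases 1 to 3, in order, so that $S_i$ lies between $B_{i-1}$ and $B_i$.

The graph $G_h$ is triangle-free. It is $3$-colorable, since the hubs form a stable set and the other vertices induce a disjoint union of paths. Every two rows are joined by an edge, so $\tw(G_h)+1\geq2^h$ and $\ta(G_h)\geq2^h/3$. Also
\[
N_h=(2m+1)N_{h-1}+2m\leq2^{h+1}N_{h-1},
\]
so $n=2^hN_h$ satisfies $\log n\leq(h+3)^2/2$. This gives Theorem~\ref{counter}(iii) for all $h\geq1$.

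\subsection{Crossings}

For a block $\Gamma$ of positive level, let $M(\Gamma)$ be its part from the last column of phase 1 to the first column of phase 5. A \emph{crossing} of a block, or of $M(\Gamma)$, is a path inside it from its first column to its last, with no internal vertex in either. A vertex in one of these two columns has only one neighbor inside. Consequently, distinct crossings of a block that are subpaths of one path are anticomplete.

\begin{lemma}\label{cross}
No block, and no set $M(\Gamma)$, has three pairwise anticomplete crossings.
\end{lemma}

\begin{proof}
We use induction on the level; level zero is clear. A crossing of $\Gamma$ contains a crossing of $M(\Gamma)$. So suppose that $P_1,P_2,P_3$ are pairwise anticomplete crossings of $M(\Gamma)$, directed from left to right. Each $P_i$ crosses phase 3 an odd number of times, each time within $A'$ or within $B_m$.

\sta{\label{first}At least two of $P_1,P_2,P_3$ make their first crossing of phase 3 within $A'$.}

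Let $R_i$ be the initial segment of $P_i$ up to its first vertex in the last column of phase 3. If no $R_i$ contains any of $u_1,\dots,u_m$, then none of them reaches $A'$, so all three cross $B_m$, a contradiction. So choose $s$ maximum such that $u_s$ lies on some $R_i$, say on $R_1$. Then $R_2$ and $R_3$ avoid $S_s\cup\{u_{s+1},\dots,u_m\}$, and so neither reaches $B_m$. This proves (\ref{first}).\medskip

The same argument applied to phase 4 shows that at least two of the paths make their last crossing of phase 3 within $B_m$. So one of them crosses phase 3 more than once, and hence at least three times. We now have five pairwise anticomplete crossings of $A'$ and $B_m$. Three of them are in the same block, a contradiction.
\end{proof}

\begin{lemma}\label{seven}
No induced subgraph of $G_h$ is a subdivision of $K_{2,7}$.
\end{lemma}

\begin{proof}
Suppose that $u$ and $u'$ are joined by seven paths with non-empty, pairwise anticomplete interiors. Both are hubs, since all other vertices have degree at most three. We may assume that the level of $u'$ is at least that of $u$, and that $u=u_i$ in phase 2 of some block.

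Let $R=B_{i-1}\cup S_i\cup B_i$; then $u'\notin R$. At least five of the paths go from $u$ into $S_i$. Each of these must leave $R$ from the first column of $B_{i-1}$ or the last column of $B_i$, so its interior contains a crossing of one of these two blocks. This contradicts Lemma~\ref{cross}.
\end{proof}

\subsection{Excluding walls}

\begin{lemma}\label{nowall}
Let $W$ be an induced subgraph of $G_h$ with maximum degree at most three, in which no two vertices of degree three are adjacent. Then $\tw(W)<750$.
\end{lemma}

\begin{proof}
Suppose not. Since $W$ is $3$-colorable, Lemma~\ref{septa} gives a weight function on $W$ with no balanced separator of size at most $50$. From now on, all sets of vertices are intersected with $W$, and neighborhoods are taken in $W$. Call a set $D$ \emph{small} if $|N(D)|\leq8$ and $D$ is disjoint from the heavy component of $W\sm N(D)$.

\sta{\label{small}If $|N(D)|\leq8$, and $D$ is covered by at most four small sets and at most ten further vertices, then $D$ is small.}

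Delete $N(D)$, the neighborhoods of the small sets, and the ten vertices. This removes at most $50$ vertices, so a heavy component remains, and it is disjoint from $D$. The heavy component of $W\sm N(D)$ contains it, and is either contained in $D$ or disjoint from $D$. This proves (\ref{small}).\medskip

\sta{\label{split}Every block $\Gamma$ has a partition $(\Gamma^-,X(\Gamma),\Gamma^+)$ such that $|X(\Gamma)|\leq2$ and $\Gamma^-$ is anticomplete to $\Gamma^+$. At level zero, $\Gamma^-=\Gamma^+=\emptyset$. At other levels, $\Gamma^+$ avoids phase 1 and $\Gamma^-$ avoids phase 5.}

By Menger's theorem, it is enough to show that $W$ contains no three disjoint crossings of $M(\Gamma)$. An edge between two disjoint crossings has an end $v$ of degree at most two in $W$. So $v$ is an end of its own crossing. But then $v$ has only one neighbor in $M(\Gamma)$, which is impossible. Thus disjoint crossings are anticomplete, and Lemma~\ref{cross} proves (\ref{split}).\medskip

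We call the sets $X(\Gamma)$ \emph{cuts}. For $\Gamma$ of positive level, let its \emph{core} $C(\Gamma)$ be the union of phases 2 to 4, the sets $B^+$ for the two blocks $B$ of phase 1, and the sets $B^-$ for the two blocks $B$ of phase 5. Then $N(C(\Gamma))$ lies in four cuts. If $\Gamma_1,\Gamma_2$ are the blocks of phase 5, then
\[
\Gamma^+\subseteq C(\Gamma)\cup X(\Gamma_1)\cup X(\Gamma_2)\cup\Gamma_1^+\cup\Gamma_2^+,\tag{$\dagger$}
\]
and symmetrically for $\Gamma^-$ and the blocks of phase 1.

\sta{\label{core}The core of every block $\Gamma$ of positive level is small.}

We use induction on the level. Call a set of rows of a block $B$ \emph{dyadic} if it is obtained from the set of all rows of $B$ by halving zero or more times. For dyadic $I$, let $\ell(B,I)$ and $r(B,I)$ be the blocks inside $B$ with row set $I$ that meet the first and the last column of $B$, respectively.

Consider phase 2 of $\Gamma$. For $1\leq i\leq m$ and dyadic $I\subseteq L$, let
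\[
J_i(I)=r(B_{i-1},I)^+\cup\{v\in S_i:v\text{ is in a row of }I\}\cup\ell(B_i,I)^-.
\]
Its neighbors lie in $\{u_i\}$ and two cuts. If $|I|=1$, it has at most one vertex. If $I$ has halves $I_1,I_2$, then by $(\dagger)$ it is covered by $J_i(I_1)$, $J_i(I_2)$, two cores of lower level and four cuts. By (\ref{small}) and induction on $|I|$, every $J_i(I)$ is small. In particular, so is $J_i(L)=B_{i-1}^+\cup S_i\cup B_i^-$.

Next let $I\subseteq U$ be dyadic, consisting of the rows of $u_p,\dots,u_q$. Let $E(I)$ be the set of vertices of phase 2 in these rows, and let
\[
J(I)=r(A,I)^+\cup E(I)\cup\ell(A',I)^-\cup\bigcup_{i=p}^qJ_i(L)\cup\bigcup_{i=p}^{q-1}X(B_i).
\]
Its neighbors lie in the four cuts $X(r(A,I))$, $X(\ell(A',I))$, $X(B_{p-1})$ and $X(B_q)$.

If $|I|=1$, then $E(I)$ is part of a row containing only one vertex with vertical edges, so each initial segment of it has at most five neighbors. Adding one vertex at a time, (\ref{small}) shows that $E(I)$ is small, and hence so is $J(I)=E(I)\cup J_p(L)$. If $I$ has halves $I_1,I_2$, then by $(\dagger)$ the set $J(I)$ is covered by $J(I_1)$, $J(I_2)$, two cores of lower level and five cuts. By (\ref{small}) and induction on $|I|$, the set $J(U)$ is small.

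The set $J(U)$ consists of phase 2 together with $A^+\cup B_0^+\cup A'^-\cup B_m^-$. The corresponding set for phase 4 is small by the same argument. These two sets and the two cuts of phase 3 cover $C(\Gamma)$. This proves (\ref{core}).\medskip

Finally, regard $G_h$ as a block in phase 3 of $G_{h+1}$; the arguments above apply equally to $W$ inside $G_{h+1}$. The core of $G_{h+1}$ is then all of $W$, which is not small. This contradicts (\ref{core}).
\end{proof}

To pass to induced minors, we use two known results.

\begin{theorem}[\cite{AAKST}]\label{wallminor}
For every $r$ there exists $t$ such that every graph with $W_{t\times t}$ as an induced minor has an induced subgraph that is a subdivision of $W_{r\times r}$ or belongs to $\mathcal L_r$.
\end{theorem}

\begin{theorem}[\cite{XVI}]\label{constellation}
For all $r,s,l$ there exists $t$ such that every graph with $K_{t,t}$ as an induced minor has one of the following:
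\begin{itemize}
\item $W_{r\times r}$ as an induced minor; or
\item a stable set of $s$ vertices and $l$ pairwise anticomplete paths disjoint from it, such that each of the $s$ vertices has a neighbor in each of the paths.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{counter}]
We have already shown (iii), and (i) is Lemma~\ref{seven}. Every subdivision of a sufficiently large wall has an induced subdivision of $W_{750\times750}$ in which no two vertices of degree three are adjacent: keep only widely spaced horizontal and vertical paths. So by Lemma~\ref{nowall}, no $G_h$ has an induced subdivision of a sufficiently large wall. Since $G_h$ is triangle-free, Theorem~\ref{wallminor} gives a wall that is an induced minor of no $G_h$. Now Theorem~\ref{constellation} with $s=2$ and $l=7$, together with Lemma~\ref{seven}, gives a complete bipartite graph that is an induced minor of no $G_h$. This proves (ii).
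\end{proof}

\section{Algorithmic consequences}\label{sec:alg}

The algorithms in \cite[Section 9]{III} use only logarithmic treewidth and bounded degeneracy. By Corollary~\ref{cor}, \textsc{Stable Set}, \textsc{Vertex Cover}, \textsc{Dominating Set} and \textsc{Coloring} are therefore solvable in polynomial time in (theta, $\mathcal L_t$, $K_t$)-free graphs, for every fixed $t$.

If $\ta(G)\leq k$, then a tree decomposition whose bags have stability number at most $8k$ can be found in time $2^{O(k^2)}n^{O(k)}$ \cite{DFGKM}. Given such a decomposition, a maximum weight stable set can be found in time $n^{O(k)}$ \cite{DMS}. This yields the following.

\begin{theorem}
For every fixed $t$, \textsc{Maximum Weight Stable Set} can be solved in time $n^{O(\log n)}$ in (theta, $\mathcal L_t$)-free graphs. In particular, this holds for even-hole-free graphs.
\end{theorem}

\end{document}
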